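\documentclass[11pt]{article}
\usepackage[margin=1in]{geometry}
\usepackage{amsmath,amssymb,amsthm,booktabs,enumitem,hyperref}
\numberwithin{equation}{section}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{corollary}[theorem]{Corollary}
\newtheorem{fact}[theorem]{Fact}
\newtheorem{imported}[theorem]{Imported Theorem}
\newcommand{\C}{\mathbb{C}}
\newcommand{\R}{\mathbb{R}}
\newcommand{\cE}{\mathcal{E}}
\newcommand{\cK}{\mathcal{K}}
\newcommand{\cM}{\mathcal{M}}
\newcommand{\cN}{\mathcal{N}}
\newcommand{\cS}{\mathcal{S}}
\newcommand{\cT}{\mathcal{T}}
\newcommand{\cV}{\mathcal{V}}
\newcommand{\cW}{\mathcal{W}}
\newcommand{\cY}{\mathcal{Y}}
\newcommand{\cZ}{\mathcal{Z}}
\newcommand{\eps}{\varepsilon}
\newcommand{\ri}{\mathrm{i}}
\newcommand{\rd}{\mathrm{d}}
\DeclareMathOperator{\Span}{span}

\title{Beating GMRES: Algebraic curves and the\\ matrix--vector complexity of normal linear systems}
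\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
GMRES solves an $n\times n$ system $Ax=b$ with at most $n$ products with $A$. Among deterministic transpose-free methods it is optimal up to a factor of about two, and recent lower bounds extend its optimality, up to constants, to randomized methods on worst-case normal matrices. We show that typical normal matrices behave differently. For almost every spectrum, a randomized transpose-free algorithm solves every normal system \emph{exactly} with $O(n^{2/3})$ products. This includes systems of condition number $1.01$ on which GMRES stagnates for $n-1$ steps.

We then determine the complexity for \emph{every} set of $n$ distinct eigenvalues. At all sufficiently high accuracies it is $\Theta(n^{2/3}+\beta)$, where $\beta$ is the largest number of eigenvalues per unit of degree on a real algebraic curve. One algorithm attains this bound without knowing the spectrum. Thus the hardness of Hermitian and unitary systems comes from the fact that lines and circles have low degree. All results concern the usual exact-arithmetic query model.
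\end{abstract}

\section{Introduction}

Is there a better way to use matrix--vector products (matvecs) than to build a Krylov subspace and search it? For linear systems, forty years of evidence suggest that there is not. Traub and Wo\'zniakowski \cite{TW} conjectured that Krylov information is optimal on every orthogonally invariant class of matrices. Chou \cite{Chou}, building on Nemirovski and Yudin \cite{NY}, proved this for deterministic algorithms, up to a factor of two. Matching lower bounds for randomized algorithms are now known on classes defined by a condition number \cite{DEM,Shamir}.

Chen, Epperly, Mahoney, Meyer, and Urschel \cite{CEMMU} recently brought the location of the eigenvalues into this theory. They study \emph{one-sided} algorithms, which can multiply by $A$ but not by $A^*$. For normal matrices with eigenvalues in a given compact set, they show that the worst-case cost of GMRES cannot be improved by more than a constant factor. Their hard matrices repeat each eigenvalue many times. This leaves open the basic form of their question: given the eigenvalues of a normal matrix, how many matvecs does a linear system cost?

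We answer this question for distinct eigenvalues and high accuracy, and the answer is usually not the cost of GMRES. It depends on a new parameter. For a finite set $\cZ\subset\C$, define the \emph{curve concentration}
\[
 \beta(\cZ):=\max\left\{\frac{\#\{\lambda\in\cZ: F(\operatorname{Re}\lambda,\operatorname{Im}\lambda)=0\}}{\deg F}\;:\;F\in\R[x,y],\ \deg F\ge1\right\}.
\]

\begin{theorem}[One-sided complexity of normal systems, informal]
Fix a set $\cZ$ of $n$ distinct nonzero numbers. Solving normal systems with spectrum $\cZ$ to high accuracy takes $\Theta(n^{2/3}+\beta(\cZ))$ one-sided matvecs with randomization, and $\Theta(n)$ without it. For almost every $\cZ$, the randomized complexity is $\Theta(n^{2/3})$.
\end{theorem}

In particular, we can say exactly when GMRES is the right algorithm in this setting.
\begin{center}
\fbox{\parbox{0.9\textwidth}{\centering\emph{At high accuracy, GMRES is optimal up to a constant factor if and only if a constant fraction of the eigenvalues lie on an algebraic curve of bounded degree.}}}
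\end{center}

\subsection{Matrix--vector algorithms and complexity}

Throughout, $\cZ=\{\lambda_1,\dots,\lambda_n\}$ consists of nonzero complex numbers, which are distinct unless we say otherwise. An algorithm receives $b\in\C^n$ and makes adaptive queries $v\mapsto Av$. It may use randomness and arbitrary Borel computations on exact numbers. Let $T(\cZ,\eps)$ be the least $t$ for which some algorithm with at most $t$ queries achieves
\[
 \|A\tilde x-b\|\le\eps\|b\|\quad\text{with probability at least }2/3
\]
for every $b$ and every normal $n\times n$ matrix $A$ with spectrum $\cZ$. The algorithm may be tailored to $\cZ$ and $\eps$. Table~\ref{tab} lists examples.

\begin{table}[t]
\centering
\caption{One-sided complexity of normal systems with $n$ distinct eigenvalues, at high accuracy.}\label{tab}
\medskip
\begin{tabular}{llll}
\toprule
Spectrum & $\beta(\cZ)$ & Deterministic & Randomized\\
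\midrule
On a line or a circle & $\Theta(n)$ & $\Theta(n)$ & $\Theta(n)$\\
An $a\times a'$ grid, $a\ge a'$ & $a$ & $\Theta(n)$ & $\Theta(n^{2/3}+a)$\\
Drawn from any density on $\C^n$ & $O(\sqrt n)$ & $\Theta(n)$ & $\Theta(n^{2/3})$\\
\bottomrule
\end{tabular}
\end{table}

\subsection{Why Krylov methods can be beaten: Mixed moments}

With $t$ matvecs we obtain only $t$ vectors, but we obtain about $t^2$ inner products. For a normal matrix and a block $G$ of starting vectors, these are the mixed moments
\[
 (A^jG)^*(A^kG)=G^*(A^*)^jA^kG .
\]
If the eigenvalues satisfy a low-degree equation, such as $\bar z=z$ or $\bar zz=1$, most of the moments are redundant. Otherwise they carry far more information than GMRES uses. A block of width $q$, run to depth about $q$, costs about $q^2$ matvecs. Its moments give the Gram matrix of about $q^3$ vectors $A^j(A^*)^kg$, most of which we never compute. At $q\approx n^{1/3}$ these vectors span $\C^n$, and we can build a copy of $(A,G)$ in other coordinates.

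In the copy we express the solution as $\sum_{j<n/q}A^jGc_j$. The Krylov space behind this formula has dimension $n$, so it is too expensive to build. Since we already know the coefficients, Horner's rule evaluates the sum with only $n/q\approx n^{2/3}$ matvecs.

\subsection{Main result I: The complexity of every simple spectrum}

\begin{theorem}[Main result I]\label{thm:main}
There is a randomized one-sided algorithm, requiring no knowledge of the spectrum, that solves every normal system with spectrum $\cZ$ exactly, with probability one, using at most
\[
 50\,\bigl(n^{2/3}+\beta(\cZ)\bigr)
\]
matvecs and polynomially many arithmetic operations. Conversely, for every $\cZ$ there is $\eps_0(\cZ)>0$ such that
\[
 T(\cZ,\eps)\ge\tfrac1{56}\bigl(n^{2/3}+\beta(\cZ)\bigr)-\tfrac32\qquad\text{for all }0\le\eps\le\eps_0(\cZ).
\]
\end{theorem}

For almost every spectrum we have $\beta(\cZ)\le2\sqrt n$ (Lemma~\ref{lem:generic}), and the complexity is $\Theta(n^{2/3})$.

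Two limitations should be noted. The threshold $\eps_0(\cZ)$ comes from a compactness argument and is not explicit, so we do not determine the complexity at moderate accuracy. Also, the algorithm inverts moment matrices that can be very ill-conditioned. We make no claim of numerical stability.

\subsection{Main result II: A speedup over GMRES at any accuracy}

The advantage over GMRES does not depend on taking $\eps$ small.

\begin{theorem}[Main result II]\label{thm:sep}\leavevmode
\begin{enumerate}[label=(\alph*)]
\item For every $n\ge2$ there is a nonempty open set of spectra with condition number at most $1.01$ on which, for a suitable $b$, GMRES has relative residual above $0.99$ after $n-1$ steps. For each such spectrum, every deterministic one-sided algorithm needs $n/2-1$ matvecs to reach $\eps=0.99$. For almost all of them, $T(\cZ,0)\le150\,n^{2/3}$.
\item Let $\cS\subset\C\setminus\{0\}$ be compact and equal to the closure of its interior. Let $\tau\ge1$, and suppose that $\max_{\cS}|p|>\eps$ for every polynomial with $p(0)=1$ and $\deg p\le\tau$. Then there is a nonempty open set of spectra in $\cS$ on which every deterministic one-sided algorithm needs $(\tau-1)/2$ matvecs to reach accuracy $\eps$. For almost all of them, $T(\cZ,0)=O(\tau^{2/3})$.
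\end{enumerate}
\end{theorem}

For example, let $\cS$ be the polar rectangle $\{\rho e^{\ri\phi}:1/\kappa\le\rho\le1,\ |\phi|\le\pi-\theta/2\}$ with $\kappa\ge600$ and $0<\theta<2\pi$, and let $0<\eps\le1/2$. By \cite{CEMMU}, the hypothesis of (b) holds with $\tau\asymp\theta^{-2}\kappa^{\pi/\theta}\log(1/\eps)$, which is the worst-case cost of GMRES on $\cS$. So there are systems on which GMRES pays this full cost while its $2/3$ power suffices.

\subsection{Technical overview}

The upper bound (Section~\ref{sec:upper}) reduces to a question about bivariate interpolation, which we settle with B\'ezout's theorem and matroid partitioning. The lower bound has three steps.

\paragraph{Step 1: From matvecs to Gram matrices.}
After a random rotation, an algorithm learns only inner products between polynomial combinations of hidden Gaussian vectors. To solve the system, it must find a combination that nearly vanishes (Section~\ref{sec:game}).

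\paragraph{Step 2: From Gram matrices to derivations.}
We show that adaptive polynomial measurements leave the hidden vectors free to move in every direction that preserves the measurements to first order. As $\eps\to0$, these motions become derivations of the field $\C$. We can then differentiate the relation found by the algorithm, although the algorithm itself is only measurable (Section~\ref{sec:limit}).

\paragraph{Step 3: Two obstructions.}
Halfway to finding its relation, the algorithm must have about $n$ dimensions of candidates left. These span about $n/t$ dimensions at a typical eigenvalue, and about $n^2/t$ measurements are needed to cover them. Only $O(t^2)$ are available, so $t\gtrsim n^{2/3}$ (Section~\ref{sec:count}). When many eigenvalues lie on a curve, its equation supplies explicit motions that preserve all measurements and destroy any relation. This gives $t\gtrsim\beta$ (Section~\ref{sec:curve}).

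\subsection{Extension: Matrix functions and repeated eigenvalues}

The algorithm learns a matrix similar to $A$, so it is not limited to linear systems.

\begin{corollary}[Matrix functions]\label{cor:fun}
The matvec budget of Theorem~\ref{thm:main} suffices to determine all eigenvalues of $A$ and to compute $f(A)b$ exactly for any given function $f$. In particular, for almost every spectrum, the adjoint product $A^*b$ can be computed from $O(n^{2/3})$ forward products.
\end{corollary}

We can also locate the transition between our bound and that of \cite{CEMMU}.

\begin{corollary}[Repeated eigenvalues]\label{cor:mult}
Let $N$ exceed a universal constant. For almost every choice of $N$ eigenvalues, each repeated $\mu$ times, the complexity at all sufficiently small $\eps$ is $\Theta(\min\{N,(\mu N)^{2/3}\})$.
\end{corollary}

Thus GMRES, which takes $N$ steps, becomes optimal when the multiplicities reach order $\sqrt N$.

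\subsection{Related work}

The closest lower bounds are those of \cite{CEMMU,DEM,Shamir}, which descend from the block Krylov simulation of Chewi et al.\ \cite{Chewi}. That method replaces $t$ queries by a Krylov space of dimension about $t^2$, so it stops at $t\approx\sqrt n$. Our Step~1 uses the same rotation idea but keeps track of what the algorithm has learned. Bounds of order $n$ were known for positive definite systems \cite{BHSW} and, in the one-sided model, for orthogonal systems \cite{DEM}. Further limits of transpose-free computation appear in \cite{HHT}. Derezi\'nski, Mahoney, Meyer, and Musco \cite{DMMM} separate randomized from deterministic solvers for backward error on ill-conditioned systems. Our separation concerns the residual and holds at condition number near one.

Polynomials in $A$ and $A^*$ have long been used for normal matrices \cite{EI,Huhtanen}. There, a low-degree curve through the spectrum is an advantage, because it shortens recurrences \cite{Ikramov}. Musco, Musco, Shah, Urschel, and West \cite{MMSUW} observe, for spectral density estimation, that the Gram matrix of a forward Krylov sequence contains the mixed moments. Recovering an operator from a moment matrix is the idea behind flat extensions \cite{CF}. Block Krylov representations combined with Horner's rule appear in sparse solvers \cite{EGGSV}, and the square-root saving is in the spirit of \cite{PS}. We know of no earlier use of these ideas to solve normal systems with $o(n)$ matvecs.

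\section{Preliminaries}

We write $\Lambda=\operatorname{diag}(\lambda_1,\dots,\lambda_n)$ and $\cK_j(A,b)=\Span\{b,Ab,\dots,A^{j-1}b\}$. The dot product $u\cdot v=\sum u_jv_j$ has no conjugation. The norm of a matrix or polynomial is the Euclidean norm of its entries or coefficients. ``Almost every'' refers to Lebesgue measure. We use B\'ezout's theorem in the form that coprime bivariate polynomials of degrees $d$ and $d'$ have at most $dd'$ common zeros.

\begin{lemma}[Examples]\label{lem:generic}
Almost every $\cZ$ has $\beta(\cZ)\le2\sqrt n$. An $a\times a'$ grid with $a\ge a'$ has $\beta=a$.
\end{lemma}
\begin{proof}
Bivariate Vandermonde determinants are nonzero polynomials in the nodes. Hence, for almost every $\cZ$, a curve of degree $D$ contains at most $\binom{D+2}2-1=D(D+3)/2$ of the points. Its ratio is at most $\min\{(D+3)/2,n/D\}\le2\sqrt n$. On the grid, the Schwartz--Zippel lemma allows at most $Da$ zeros, and a line attains $a$.
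\end{proof}

A \emph{derivation} is an additive map $\partial$ with $\partial(xy)=x\,\partial y+y\,\partial x$. Derivations of $\C$ form a complex vector space. We apply them entrywise to matrices and coefficientwise to polynomials.

\begin{fact}[Extension of derivations {\cite[Ch.~VIII]{Lang}}]\label{fact:der}
Every derivation from a subring of $\C$ into $\C$ extends to a derivation of $\C$.
\end{fact}

A semialgebraic set has \emph{complexity at most $c$} if it is a Boolean combination of at most $c$ polynomial inequalities of degree at most $c$, with arbitrary real coefficients. The complexity of a function is that of its graph.

\begin{fact}[Semialgebraic sets {\cite[Ch.~2]{BCR}, \cite[Ch.~5]{YC}}]\label{fact:semi}\leavevmode
\begin{enumerate}[label=(\alph*)]
\item A fixed first-order formula, applied to sets of bounded complexity, defines a semialgebraic set of bounded complexity. Such a set meets each line in a bounded number of intervals.
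\item A semialgebraic function $[1,\infty)\to\R$ grows at most polynomially at infinity.
\item The boundary of a subset of $[0,1]^d$ of complexity at most $c$ meets $O_{c,d}(\rho^{1-d})$ cubes of the grid of mesh $\rho$.
\end{enumerate}
\end{fact}

\section{Moments and Horner's rule: The upper bound}\label{sec:upper}

\subsection{The algorithm}

Let $g_1,g_2,\dots$ be independent Gaussian vectors. They may be taken real, so real systems need only real arithmetic.
\begin{enumerate}
\item For $q=1,2,\dots$, set $G=[b,g_1,\dots,g_{2q}]$ and compute $A^jG$ for $j\le2q+1$, reusing earlier products. Let $\Phi$ be the matrix with block columns $A^j(A^*)^kG$ for $j+k\le q$. Without forming $\Phi$, compute $\Phi^*\Phi$ and $\Phi^*A\Phi$ from the identity
\[
 \bigl(A^j(A^*)^kG\bigr)^*A^e\bigl(A^{j'}(A^*)^{k'}G\bigr)=\bigl(A^{j+k'}G\bigr)^*\bigl(A^{j'+k+e}G\bigr),\qquad e\in\{0,1\},
\]
which holds by normality. Stop when $\Phi^*\Phi$ has rank $n$.
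\item Use $\Phi^*\Phi$ to select $n$ independent columns of $\Phi$, and call this matrix $X$. From the known inner products, compute
\[
 \hat A=(X^*X)^{-1}X^*AX=X^{-1}AX,\qquad \hat G=(X^*X)^{-1}X^*G=X^{-1}G .
\]
Let $\hat b$ be the first column of $\hat G$.
\item With $\ell=\lceil n/(2q)\rceil$, find vectors $c_j$ such that $\sum_{j<\ell}\hat A^j\hat Gc_j=\hat A^{-1}\hat b$.
\item Return $x=Gc_0+A\bigl(Gc_1+A(Gc_2+\cdots)\bigr)$.
\end{enumerate}
Multiplying the equation in step 3 by $X$ shows that $x=A^{-1}b$. The cost is $(2q+1)^2+\ell-1$ matvecs. It remains to bound $q$ and to check that step 3 is solvable.

\subsection{Bivariate interpolation}

For $\cY\subseteq\cZ$, let $h(\cY)$ be the dimension of the space of functions on $\cY$ given by polynomials of degree at most $q$ in $(\operatorname{Re}z,\operatorname{Im}z)$. Complex polynomials in $(z,\bar z)$ give the same dimension.

\begin{lemma}[Curves are the only obstruction]\label{lem:hilbert}
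If $q^3\ge n$ and $q^2\ge2\beta(\cZ)$, then $|\cY|\le2q\,h(\cY)$ for every $\cY\subseteq\cZ$.
\end{lemma}
\begin{proof}
Write $h=h(\cY)$. The claim is clear if $|\cY|\le q$. Otherwise $h\ge q+1$, since products of $q$ affine functions interpolate arbitrary data on $q+1$ points. If no nonzero polynomial of degree at most $q$ vanishes on $\cY$, then $h=\binom{q+2}2$ and $2qh\ge q^3\ge n$.

In the remaining case, let $F$ be the greatest common divisor of the real polynomials of degree at most $q$ that vanish on $\cY$, and let $k=\deg F\ge0$. Counting multiples of $F$ gives
\[
 h\ge\tbinom{q+2}2-\tbinom{q-k+2}2\ge kq/2 .
\]
So $F$ vanishes on at most $k\beta(\cZ)\le qh$ points of $\cY$. The other points are common zeros of the cofactors, which form a linear space with no common factor. This space contains a nonzero constant or two coprime polynomials: fix a nonzero member, and choose another that is divisible by none of its irreducible factors. By B\'ezout's theorem, at most $q^2\le qh$ points remain.
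\end{proof}

\begin{imported}[Matroid partitioning {\cite{Edmonds}}]\label{imp:matroid}
A finite family of vectors can be partitioned into $r$ linearly independent sets if every subfamily has size at most $r$ times its rank.
\end{imported}

\begin{proof}[Proof of Theorem~\ref{thm:main} (upper bound) and Corollary~\ref{cor:fun}]
Let $q_0=\lceil\max\{n^{1/3},\sqrt{2\beta(\cZ)}\}\rceil$. By Lemma~\ref{lem:hilbert} and Imported Theorem~\ref{imp:matroid}, we can split $\cZ$ into $2q_0$ classes, on each of which polynomials of degree at most $q_0$ in $(z,\bar z)$ interpolate arbitrary data. If $g_j$ is the sum of unit eigenvectors over the $j$th class, then $\Phi$ has rank $n$. So some $n\times n$ minor of $\Phi$ is a nonzero polynomial in the $g_j$, and step 1 almost surely stops at some $q\le q_0$.

For any $q$, split $\cZ$ into $2q$ classes of size at most $\ell$. The same argument, with univariate interpolation, shows that $[G,AG,\dots,A^{\ell-1}G]$ almost surely has rank $n$. Hence step 3 is solvable.

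At termination, $\Phi$ has at most $9q^3$ columns, so $n\le9q^3$ and $\ell-1\le2n^{2/3}$. The total cost is at most
\[
 (2q_0+1)^2+2n^{2/3}\le25\max\{n^{2/3},2\beta(\cZ)\}+2n^{2/3}\le50\bigl(n^{2/3}+\beta(\cZ)\bigr).
\]
All other work is linear algebra on matrices of polynomial size. For the corollary, note that $\hat A$ has the eigenvalues of $A$, and replace $\hat A^{-1}\hat b$ by $f(\hat A)\hat b$ in step 3. The adjoint is the case $f(z)=\bar z$.
\end{proof}

\section{Reduction: From matvecs to Gram matrices}\label{sec:game}

This section and the next allow repeated eigenvalues. Let $\Xi\in\C^{n\times r}$ have rows $\xi_1,\dots,\xi_n$. For a row vector of polynomials $w\in\C[z]^r$, define $w\star\Xi\in\C^n$ by
\[
 (w\star\Xi)_i:=w(\lambda_i)\cdot\xi_i .
\]
The constant vectors $e_1,\dots,e_r$ give the columns of $\Xi$, and $(zw)\star\Xi=\Lambda(w\star\Xi)$.

The \emph{Gram game} of length $m\ge r$ is played against a hidden standard complex Gaussian matrix $\Xi$. For $0\le s\le r$, set $\cW_s=\Span\{e_1,\dots,e_s\}$. For $r\le s<m$, the player sees the Gram form
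\[
 (u,v)\mapsto(u\star\Xi)^*(v\star\Xi)\qquad\text{on }\cW_s,
\]
chooses $v\in\cW_s$ by a deterministic Borel rule, and sets $\cW_{s+1}=\cW_s+\Span\{zv\}$. We call the $e_j$ and the chosen vectors $zv$ the \emph{generators}. The player \emph{$\eps$-wins} if some unit vector $w\in\cW_m$ has $\|w\star\Xi\|\le\eps\|\Xi\|$. We call $(m,r)$ \emph{feasible} if, for every $\eps>0$, some strategy $\eps$-wins with probability at least $2/3$.

\begin{lemma}[Simulation]\label{lem:sim}
If $T(\cZ,\eps)\le t$ for all $\eps>0$, then $(m,r)=(2t+3,t+2)$ is feasible.
\end{lemma}
\begin{proof}
Run the algorithm on $A=U\Lambda U^*$ and $b=U(e_1\star\Xi)$, where $U$ is Haar unitary and independent of the first column of $\Xi$ and of the algorithm's seed. Treat the output as query number $t+1$. We sample $U$ as it is needed. Given its restriction to an adaptively exposed subspace $\cE$, it is a Haar isometry from $\cE^\perp$ onto $(U\cE)^\perp$. So we can enlarge $\cE$ in two ways.
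\begin{enumerate}[label=(\roman*)]
\item For a unit vector $y\perp U\cE$, let $U^*y$ be the normalized projection onto $\cE^\perp$ of the next unused column of $\Xi$.
\item For a unit vector $y\perp\cE$, let $Uy$ be the normalized projection onto $(U\cE)^\perp$ of a fresh auxiliary Gaussian vector.
\end{enumerate}
Use (ii) to produce $b$. On a query $y$, use (i) if necessary to place $U^*y$ in $\cE$. Then use (ii) if necessary to place $\Lambda U^*y$ in $\cE$, and answer $U\Lambda U^*y$.

Gram--Schmidt uses only inner products. By induction, the player therefore knows vectors $w_j\in\cW_s$ for which the $w_j\star\Xi$ form an orthonormal basis of $\cE$, and knows their images under $U$. So the player can find $v\in\cW_s$ with $v\star\Xi=U^*y$, play $v$, and compute the answer. For the last query, $w=zv-e_1\in\cW_m$ has $\|w\|\ge1$ and $\|w\star\Xi\|=\|A\tilde x-b\|$. Success of the algorithm is thus an $\eps$-win. Fix the seed and the auxiliary vectors by averaging.
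\end{proof}

Define the backward shift $\sigma w=(w-w(0))/z$. Since $\sigma(zv)=v$, every play satisfies
\begin{equation}\label{eq:W}
 \cW_s\subseteq\cW_{s+1},\qquad \dim\cW_s\le m,\qquad \sigma\cW_s\subseteq\cW_s,\qquad \deg w<m\ \text{ for }w\in\cW_s .
\end{equation}
We attach three more spaces to a play. The real space $\cT_s$ consists of the perturbations $\Delta\in\C^{n\times r}$ that preserve the Gram form to first order:
\[
 (u\star\Delta)^*(v\star\Xi)+(u\star\Xi)^*(v\star\Delta)=0\qquad\text{for all }u,v\in\cW_s .
\]
The complex space $\cM_s$ is spanned by the matrices with rows $\overline{(u\star\Xi)_i}\,v(\lambda_i)$, for $u,v\in\cW_s$. Finally, $\cN_s$ is the annihilator of $\cM_s$ under the entrywise dot product. The definitions give
\begin{gather}
 \cN_s\subseteq\cT_s,\qquad (u\star\Xi)^*(v\star\Delta)=0\quad\text{for }u,v\in\cW_s,\ \Delta\in\cN_s,\label{eq:N}\\
 0=\cM_0\subseteq\dots\subseteq\cM_m,\qquad\dim\cM_s\le m^2,\qquad\dim\cM_{s+1}\le\dim\cM_s+2m.\label{eq:M}
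\end{gather}

\section{Semialgebraic geometry: From Gram matrices to derivations}\label{sec:limit}

\subsection{Adaptive measurements}

The next lemma says that a function chosen after some measurements is rarely small unless it is also flat in the unmeasured directions. The bound is uniform over all strategies.

\begin{lemma}[Unmeasured directions remain free]\label{lem:free}
For all $c,d,M$ and $\eta>0$ there is $L$ with the following property. Let $\Omega\subseteq(0,1)^d$ be open. Suppose that, for each $x\in\Omega$, smooth functions $\phi_1,\dots,\phi_M,\Psi:\Omega\to\R$ of complexity at most $c$ are chosen in order. Each is chosen by a Borel rule from the values at $x$ of the preceding $\phi_j$. Then, for all $x$ outside a set of measure at most $\eta$,
\[
 |\rd\Psi_x(v)|\le L\,|\Psi(x)|\,\|v\|\qquad\text{whenever }(\rd\phi_1)_x(v)=\dots=(\rd\phi_M)_x(v)=0 .
\]
\end{lemma}
\begin{proof}
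We induct on $M$, for all $c,d,\eta$ at once.

Let $M=0$ and fix $a>0$. For large $L$, no positive differentiable function $\psi$ on $[0,a]$ of a given bounded complexity satisfies $\psi'\ge L\psi$. Otherwise, the infimum of $\psi(a)/\psi(0)$ over these functions would be a finite semialgebraic function of $L$ that is at least $e^{aL}$, contrary to Fact~\ref{fact:semi}(b). Write $\nabla_i$ for the $i$th partial derivative. On a line parallel to the $i$th axis, the set $\{|\nabla_i\Psi|>L|\Psi|\}$ is a union of boundedly many intervals. On each of them $\Psi$ is strictly monotone and has at most one zero. An interval longer than $2a$ would yield a forbidden $\psi$, after a change of sign or direction. So the set has measure $O_{c,d}(a)$. Take $a$ small and sum over $i$.

Now let $M\ge1$. The function $\phi=\phi_1$ does not depend on $x$. By the case $M=0$, there is $L_0$ such that
\[
 \Omega'=\{x\in\Omega:\|\nabla\nabla_i\phi\|\le L_0|\nabla_i\phi|\text{ for all }i\}
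\]
omits measure at most $\eta/4$ from $\Omega$. By Fact~\ref{fact:semi}(c), for a small mesh $\rho=\rho(c,d,\eta)$, the open grid cubes inside $\Omega'$ omit measure at most $\eta/2$. We also require $\rho L_0\sqrt d\le\log2$. On each such cube, Gr\"onwall's inequality shows that each $\nabla_i\phi$ either vanishes identically or keeps its sign and varies by a factor of at most two.

Set $\eta'=\eta\rho^d/(4d)$. If $\phi$ is constant on the cube, apply the induction hypothesis there with tolerance $\eta'$. Otherwise, rescale $\phi$ and permute coordinates so that $1\le\nabla_d\phi\le2$ and all $|\nabla_i\phi|\le2$. If $d=1$, only $v=0$ is allowed and we are done. If $d>1$, each level set of $\phi$ is a smooth graph of bounded complexity over an open subset of $(0,1)^{d-1}$. On it the remaining choices form a scheme with $M-1$ measurements, and its tangent vectors do not lengthen under projection. Apply the induction hypothesis to each level set with tolerance $\eta'$. The coordinates $(x_1,\dots,x_{d-1},\phi)$ have Jacobian at least one, and the range of $\phi$ has length at most $2d$. By Fubini's theorem, the exceptional set in the cube has measure at most $2d\eta'$. There are at most $\rho^{-d}$ cubes, which completes the induction.
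\end{proof}

\subsection{The limiting play}

Fix a finite set of complex numbers containing the $\lambda_i$, and call its elements the \emph{parameters}. Put $\cW_{m+1}=\cW_m$.

\begin{proposition}[Limiting play]\label{prop:limit}
Let $(m,r)$ be feasible, and let $H$ be a nonzero polynomial on $\C^{n\times r}$. There is a sequence of plays, indexed by $\nu$, along which $\Xi^\nu$ and the subspaces $\cW_s^\nu,\cT_s^\nu,\cM_s^\nu,\cN_s^\nu$ converge. The limits, written without $\nu$, satisfy \eqref{eq:W}--\eqref{eq:M} and the following, for $0\le s\le m$.
\begin{enumerate}[label=(\alph*)]
\item $H(\Xi)\ne0$, and $w\star\Xi=0$ for some nonzero $w\in\cW_m$.
\item For each $\Delta\in\cT_s$, some derivation $\partial$ of $\C$ kills the parameters and has $\partial\Xi=\Delta$ and $\partial\cW_{s+1}\subseteq\cW_{s+1}$.
\item For each $\Delta\in\cN_s$, some derivation $\partial$ of $\C$ kills the parameters and has $\partial\Xi=\Delta$ and $\partial\cM_s\subseteq\cM_s$.
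\end{enumerate}
\end{proposition}
\begin{proof}
For each $\nu$, take a strategy that $(1/\nu)$-wins with probability at least $2/3$. An \emph{$s$-expression} is an integer polynomial in the parameters, the entries of $\Xi$, the coefficients of the generators of $\cW_{s+1}$, and the conjugates of all these. We differentiate it with respect to $\Xi$, holding the generators fixed. The generators of $\cW_{s+1}$ are determined by at most $2m^2$ adaptive real quadratic measurements, namely the entries of the Gram form on $\cW_s$. The common kernel of their differentials is $\cT_s$.

Choose a compact subset of $\{H\ne0\}$ with Gaussian probability at least $5/6$. There are countably many expressions. Apply Lemma~\ref{lem:free} to their real and imaginary parts, on a box around the compact set, with failure probabilities summing to less than $1/2$. For each $\nu$ we obtain a winning $\Xi^\nu$ in the compact set at which every $s$-expression $\Psi$ satisfies
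\begin{equation}\label{eq:logder}
 |\rd\Psi(\Delta)|\le L_\Psi\,|\Psi|\,\|\Delta\|\qquad\text{for all }\Delta\in\cT_s^\nu,
\end{equation}
with $L_\Psi$ independent of $\nu$. By the quotient rule, \eqref{eq:logder} also holds for quotients of $s$-expressions with nonzero denominator. Pass to a subsequence along which $\Xi^\nu$ and the winning unit vectors converge, and the subspaces have constant dimensions and converge. This proves (a), and \eqref{eq:W}--\eqref{eq:M} pass to the limit.

For (b), choose a basis of $\cW_{s+1}^\nu$ from the generators, and multiply it by the inverse of a maximal square submatrix whose determinant has largest modulus. By Cramer's rule, the entries of the new basis have modulus at most one and are quotients of $s$-expressions. Along a subsequence they are given by fixed formulas and converge to a basis of $\cW_{s+1}$. Let $a^\nu$ list these entries, the parameters, and the entries of $\Xi^\nu$, and let $a$ be its limit.

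Choose $\Delta^\nu\in\cT_s^\nu$ tending to $\Delta$. By \eqref{eq:logder}, the vectors $\rd a^\nu(\Delta^\nu)$ are bounded. Let $\dot a$ be a subsequential limit. If an integer polynomial $Q$ vanishes at $a$, then $Q(a^\nu)\to0$, and \eqref{eq:logder} applied to $Q(a^\nu)$ gives $\nabla Q(a)\cdot\dot a=0$. So $Q(a)\mapsto\nabla Q(a)\cdot\dot a$ is a well-defined derivation on $\mathbb Z[a]$. Extend it by Fact~\ref{fact:der}. It sends $\Xi$ to $\Delta$ and kills the parameters. It also kills a basis of $\cW_{s+1}$, and hence maps that space into itself.

For (c), repeat the argument with a basis of $\cM_s^\nu$ and with $\Delta^\nu\in\cN_s^\nu$. Replace each derivative $\rd\Psi(\Delta^\nu)$ by its complex-linear part $\frac12(\rd\Psi(\Delta^\nu)-\ri\,\rd\Psi(\ri\Delta^\nu))$. This obeys \eqref{eq:logder}, because both $\Delta^\nu$ and $\ri\Delta^\nu$ lie in $\cT_s^\nu$. The basis entries are rational functions of $\overline\Xi$ alone, so they are again killed.
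\end{proof}

\section{Counting dimensions: The $n^{2/3}$ lower bound}\label{sec:count}

\begin{theorem}[A bound for every spectrum]\label{thm:count}
If every eigenvalue has multiplicity at most $n^{1/3}$ and $(m,r)$ is feasible, then $m>n^{2/3}/8$.
\end{theorem}
\begin{proof}
Suppose that $m\le n^{2/3}/8$. As $m\ge1$, this forces $m\le n/22$. Moreover, any $m$ distinct eigenvalues account for at most $n/8$ indices. Take the limiting play and the relation $w$ from Proposition~\ref{prop:limit}. For any derivation that kills the parameters, differentiating $w\star\Xi=0$ gives
\begin{equation}\label{eq:diff}
 w\star\partial\Xi=-(\partial w)\star\Xi .
\end{equation}

\textbf{The halfway point.} Let $d_s=\dim\{w\star\Delta:\Delta\in\cN_s\}$. Since $\cN_0$ is the whole space and $w$ has fewer than $m$ zeros, $d_0\ge7n/8$. For $\Delta\in\cN_m$, Proposition~\ref{prop:limit}(b) and \eqref{eq:diff} place $w\star\Delta$ in $\cW_m\star\Xi$. By \eqref{eq:N} it is also orthogonal to that space, so $d_m=0$. By \eqref{eq:M}, $d_s$ drops by at most $2m$ in each step. Hence we can fix $s$ with $2n/5\le d_s\le n/2$.

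\textbf{Many candidates remain.} Let $\cV$ be the complex vector space of all $\partial w$, where $\partial$ kills the parameters and maps $\cM_s$ into itself. Proposition~\ref{prop:limit}(c) and \eqref{eq:diff} give $\dim\cV\ge d_s\ge2n/5$. Write $\cV(\lambda)=\{v(\lambda):v\in\cV\}$. Members of $\cV$ have degree less than $m$, so evaluation at any $m$ distinct points is injective on $\cV$. Therefore
\begin{equation}\label{eq:spread}
 \dim\cV(\lambda_i)\ge\frac{2n}{5m}\qquad\text{for all but at most $n/8$ indices $i$.}
\end{equation}

\textbf{The candidates have been measured.} Consider the vectors $a\in\C^n$ for which the matrix with rows $a_jw(\lambda_j)$ lies in $\cM_s$. They form the annihilator of $w\star\cN_s$, which has dimension $n-d_s\ge n/2$. Choose a set $I$ of $n-d_s$ coordinates onto which this space projects bijectively. For $i\in I$, take the vector $a$ that equals $1$ at $i$ and $0$ on the rest of $I$. Apply the derivations defining $\cV$ to its matrix. We find that, for each $v\in\cV$, some member of $\cM_s$ has row $i$ equal to $v(\lambda_i)$ and all other rows in $I$ equal to zero. By \eqref{eq:M} and \eqref{eq:spread},
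\[
 m^2\ge\dim\cM_s\ge\sum_{i\in I}\dim\cV(\lambda_i)\ge\frac{3n}8\cdot\frac{2n}{5m}.
\]
This contradicts $m^3\le n^2/512$.
\end{proof}

\section{Algebraic curves: The $\beta$ lower bound}\label{sec:curve}

\begin{theorem}[A bound for spectra on curves]\label{thm:curve}
Let $F\in\R[x,y]$ have degree $D\ge1$ and be irreducible over $\C$. If $F$ vanishes at $n'$ points of $\cZ$ and $(m,r)$ is feasible, then $n'\le5Dm+3D^2$.
\end{theorem}

In this section, indices run over these $n'$ points only. Vectors such as $w\star\Xi$ are restricted to them, and perturbations $\Delta$ are zero in all other rows. Those rows then contribute nothing to the equations defining $\cT_s$.

\subsection{Divided differences on a curve}

Set $P(z,\zeta)=F\bigl(\frac{z+\zeta}2,\frac{z-\zeta}{2\ri}\bigr)$, so that $P(\lambda_i,\bar\lambda_i)=0$ and $\overline{P(z,\zeta)}=P(\bar\zeta,\bar z)$. Then $P$ has the same degree $k$ in each variable, with $1\le k\le D$. Let $\ell(z)\ne0$ be the coefficient of $\zeta^k$. Define a Hermitian matrix $R$ by
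\[
 R_{ii}=0,\qquad R_{ij}=\frac{P(\lambda_j,\bar\lambda_i)}{|\lambda_i-\lambda_j|^2}\quad(i\ne j).
\]
Let $p(a)=(1,a,\dots,a^{k-1})^\top$. Define a polynomial vector $\gamma(z,\zeta)$ and a $k\times k$ polynomial matrix $B(z,a)$ through the B\'ezoutian identities
\[
 \gamma(z,\zeta)^\top p(a)=\frac{P(z,a)-P(z,\zeta)}{a-\zeta},\qquad
 B(z,a)\,p(c)=\frac{P(z,c)\,p(a)-P(z,a)\,p(c)}{c-a}.
\]
The matrix $B$ has degree at most $k$ in $z$ and at most $k-1$ in $a$. Its coefficient of $a^{k-1}$ is $\ell(z)$ times the identity.

We extend the product $\star$ to polynomial matrices $f\in\C[z]^{k\times r}$ by setting
\[
 f[i]=\gamma(\lambda_i,\bar\lambda_i)^\top f(\lambda_i),\qquad(f\star\Xi)_i=f[i]\cdot\xi_i .
\]
For a space $\cW\subseteq\C[z]^r$, let $\cW^k$ denote the matrices whose $k$ rows lie in $\cW$. Finally, let
\[
 \sigma_uf=\frac{f-f(u)}{z-u}=\sum_{j\ge1}u^{j-1}\sigma^jf .
\]

\begin{lemma}[The kernel $R$ turns differences into shifts]\label{lem:kernel}
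For $i\ne j$, $w\in\C[z]^r$, and $f\in\C[z]^{k\times r}$,
\begin{align}
 R_{ij}\bigl(w(\lambda_i)-w(\lambda_j)\bigr)&=\bigl(p(\bar\lambda_i)\,\sigma_{\lambda_i}w\bigr)[j],\label{eq:k1}\\
 R_{ij}\bigl(f[i]-f[j]\bigr)&=\bigl(\sigma_{\lambda_i}(B(\cdot,\bar\lambda_i)f)\bigr)[j].\label{eq:k2}
\end{align}
\end{lemma}
\begin{proof}
Put $\Gamma=\gamma(\lambda_j,\bar\lambda_j)^\top p(\bar\lambda_i)=P(\lambda_j,\bar\lambda_i)/(\bar\lambda_i-\bar\lambda_j)$. Then $R_{ij}=\Gamma/(\lambda_i-\lambda_j)$, which gives \eqref{eq:k1}. For \eqref{eq:k2} we use two identities:
\begin{align*}
 P(z,\zeta)=0&\implies\gamma(z,\zeta)^\top B(z,a)=\bigl(\gamma(z,\zeta)^\top p(a)\bigr)\gamma(z,\zeta)^\top,\\
 P(z,a)=0&\implies B(z,a)=p(a)\,\gamma(z,a)^\top .
\end{align*}
To check them, multiply on the right by $p(c)$. Both sides of the first become $\frac{P(z,a)P(z,c)}{(a-\zeta)(c-\zeta)}$, and both sides of the second become $p(a)\frac{P(z,c)}{c-a}$. Applying the first at $z=\lambda_j$ and the second at $z=\lambda_i$, the right side of \eqref{eq:k2} equals $(\Gamma f[j]-\Gamma f[i])/(\lambda_j-\lambda_i)$.
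\end{proof}

\subsection{Motions that preserve the Gram form}

\begin{lemma}[Invisible motions]\label{lem:motion}
Let $S$ be skew-Hermitian with zero diagonal. Set $K_{ij}=S_{ij}R_{ij}$ and $\Delta=K\Xi$.
\begin{enumerate}[label=(\alph*)]
\item In any play, if $S$ annihilates $(\sigma\cW_s)^k\star\Xi$, then $\Delta\in\cT_s$.
\item If $f\star\Xi=0$, then $(f\star\Delta)_i=\bigl(S(y_i\star\Xi)\bigr)_i$, where $y_i=\sigma_{\lambda_i}(B(\cdot,\bar\lambda_i)f)$.
\end{enumerate}
\end{lemma}
\begin{proof}
For $w\in\cW_s$ we have
\[
 (w\star\Delta)_i=\bigl(K(w\star\Xi)\bigr)_i+\sum_jS_{ij}R_{ij}\bigl(w(\lambda_i)-w(\lambda_j)\bigr)\cdot\xi_j .
\]
By \eqref{eq:k1} and $S_{ii}=0$, the sum is the $i$th entry of $S$ applied to a vector of $(\sigma\cW_s)^k\star\Xi$. It therefore vanishes, and $w\star\Delta=K(w\star\Xi)$. Since $K$ is skew-Hermitian, (a) follows. The same expansion with \eqref{eq:k2} gives (b).
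\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:curve}]
Suppose that $n'>5Dm+3D^2$. We show by induction on $s=r,\dots,m$ that, in a limiting play,
\begin{equation}\label{eq:inj}
 f\mapsto f\star\Xi\quad\text{is injective on }\cW_s^k .
\end{equation}
For $s=m$ this is a contradiction: take $f$ to have the relation $w$ as its only nonzero row.

\textbf{Base case.} The space $\cW_r^k$ consists of the constant matrices. The entries of $\gamma$ have total degree below $D$ and distinct degrees below $k$ in $\zeta$. A nontrivial combination of them is thus coprime to $P$ and vanishes at fewer than $D^2$ of our points. So any $D^2$ of the vectors $\gamma(\lambda_i,\bar\lambda_i)$ span $\C^k$, and we can greedily select $r$ disjoint bases among them. If the columns of $\Xi$ are the indicators of these bases, then \eqref{eq:inj} holds for $s=r$. Hence some maximal minor $H(\Xi)$ of this map is a nonzero polynomial. Apply Proposition~\ref{prop:limit} with this $H$, and include the entries of all $\gamma(\lambda_i,\bar\lambda_i)$ among the parameters.

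\textbf{Finding a test functional.} Assume \eqref{eq:inj} for some $s<m$, and suppose that a nonzero $f\in\cW_{s+1}^k$ has $f\star\Xi=0$. Then $f\notin\cW_s^k$. Also $\ell f\notin\cW_s^k$, since each $\sigma_u$ preserves $\cW_s^k$ and removes a factor $z-u$. Let $j\ge1$ be least such that $g=\sigma^j(\ell f)$ lies in $\cW_s^k$. Because $\cW_s$ contains the constants, minimality implies $g\notin(\sigma\cW_s)^k$.

By \eqref{eq:inj}, there is a set $J$ of at most $km$ indices on which evaluation is a bijection $\cW_s^k\to\C^J$. So there is a row vector $\psi$, supported on $J$, that annihilates $(\sigma\cW_s)^k\star\Xi$ and has $\psi(g\star\Xi)=1$. Define
\[
 y(u,a)=\sigma_u\bigl(B(\cdot,a)f\bigr),\qquad Q(u,a)=\psi\bigl(y(u,a)\star\Xi\bigr).
\]
Both have degree below $m+k$ in $u$ and below $k$ in $a$. The coefficient of $u^{j-1}a^{k-1}$ in $y$ is $g$, so $Q\ne0$. Thus $Q$ is coprime to $P$, and $Q(\lambda_i,\bar\lambda_i)=0$ for at most $D(m+2D)$ indices.

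\textbf{Constructing motions.} Since $\cT_s$ is defined as a limit, we first work in the approximating plays. The kernel of $\sigma$ on $\cW_s^\nu$ is always the space of constants, so $\sigma\cW_s^\nu\to\sigma\cW_s$. As evaluation on $J$ is bijective in the limit, there are $\psi^\nu\to\psi$, supported on $J$, that annihilate $(\sigma\cW_s^\nu)^k\star\Xi^\nu$.

Consider the vectors $v^\nu\in\C^{n'}$ that vanish on $J$ and are orthogonal both to $(\sigma\cW_s^\nu)^k\star\Xi^\nu$ and to all $y(u,a)\star\Xi$. They form a space of dimension at least $n'-3km-k^2$. Along a subsequence, these spaces converge to a space $\cV$ satisfying the same bound. The matrix $S^\nu=v^\nu\psi^\nu-(v^\nu\psi^\nu)^*$ has zero diagonal and meets the hypothesis of Lemma~\ref{lem:motion}(a). Passing to the limit, for every $v\in\cV$ the motion $\Delta$ built from $S=v\psi-(v\psi)^*$ lies in $\cT_s$. By Lemma~\ref{lem:motion}(b),
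\[
 (f\star\Delta)_i=v_i\,Q(\lambda_i,\bar\lambda_i).
\]

\textbf{Counting.} As $v$ ranges over $\cV$, these vectors fill a space of dimension at least
\[
 n'-3km-k^2-D(m+2D)>km .
\]
On the other hand, apply the derivation from Proposition~\ref{prop:limit}(b) to $f\star\Xi=0$. It gives $f\star\Delta=-(\partial f)\star\Xi\in\cW_{s+1}^k\star\Xi$, and this space has dimension at most $km$. The contradiction proves \eqref{eq:inj} for $s+1$.
\end{proof}

\subsection{Putting it all together: Proof of Theorem~\ref{thm:main}}

\begin{proof}[Proof of Theorem~\ref{thm:main} (lower bound)]
The integer $T(\cZ,\eps)\le n$ is monotone in $\eps$. It therefore takes its maximum $t$ over $\eps>0$ on some interval $(0,\eps_0]$, and $T(\cZ,0)\ge t$. By Lemma~\ref{lem:sim}, a game of length $m=2t+3$ is feasible. Theorem~\ref{thm:count} gives $n^{2/3}<8m$.

Degrees add under multiplication, so the maximum defining $\beta(\cZ)$ is attained by some $F$ that is irreducible over $\R$. Write $\beta(\cZ)=n'/D$ for this $F$. If $n'\le6D^2$, then $\beta(\cZ)\le\sqrt{6n}<20m$. If $n'>6D^2$, then $F$ is irreducible over $\C$. Indeed, otherwise its real zeros would be common zeros of two conjugate coprime factors, and there would be at most $D^2/4$ of them. Theorem~\ref{thm:curve} now gives $\beta(\cZ)\le10m$. In both cases, $n^{2/3}+\beta(\cZ)\le28(2t+3)$.
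\end{proof}

\begin{proof}[Proof of Corollary~\ref{cor:mult}]
Let $n=\mu N$. Suppose first that $\mu\le\sqrt N$, or equivalently $\mu\le n^{1/3}$. Lemma~\ref{lem:sim} and Theorem~\ref{thm:count} give the lower bound. For the upper bound, run the algorithm with $q=\lceil n^{1/3}\rceil$. For almost every spectrum, a sub-multiset $\cY$ with $N'$ distinct points has $h(\cY)=\min\{N',\binom{q+2}2\}$, so $|\cY|\le2q\,h(\cY)$. Thus $\Phi$ has rank $n$ as before. For step 3, list equal eigenvalues consecutively and deal them cyclically into $2q$ classes. Each class consists of at most $\lceil n/(2q)\rceil$ eigenvalues, all distinct, so the earlier argument applies.

If $\mu>\sqrt N$, GMRES gives the upper bound $N$. Padding a system by a direct summand shows that the complexity is nondecreasing in $\mu$. The case $\mu=\lfloor\sqrt N\rfloor$ then gives the lower bound $\Omega(N)$.
\end{proof}

\section{Deterministic algorithms: The separation from GMRES}

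We use the resisting oracle of \cite{NY,Chou}, whose short proof we include in the form needed here.

\begin{lemma}[Resisting oracle]\label{lem:det}
Let $c\in\C^n$ have no zero entry, and let $2t+2\le n$. For every deterministic one-sided algorithm with $t$ queries, there is a unitary $U$ with $Uc=c$ such that the output on $(U\Lambda U^*,c)$ lies in $U\cK_{2t+2}(\Lambda,c)$.
\end{lemma}
\begin{proof}
The space $\cK_j=\cK_j(\Lambda,c)$ has dimension $j$ for $j\le n$. After $j$ queries we will have defined $U$ as an isometry on $\cK_{2j+1}$, starting from $Uc=c$. Given the next query $v$, extend $U$ to $\cK_{2j+2}$ so that its range contains $v$. Extend it arbitrarily to $\cK_{2j+3}$ and answer $U\Lambda U^{-1}v$. At the end, extend $U$ to $\cK_{2t+2}$ so that its range contains the output, and then extend it to a unitary matrix.
\end{proof}

The algorithm's residual is therefore at least that of GMRES on $(\Lambda,c)$ after $2t+2$ steps. This is positive when $2t+2<n$, which gives the deterministic column of Table~\ref{tab}.

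\begin{imported}[Discretization {\cite[Sec.~6.3]{CEMMU}}]\label{imp:disc}
For a nonempty compact $\cS\subset\C$ and $\tau\ge0$, there are at most $2\tau+1$ points $\lambda_i\in\cS$ and probability weights $\omega_i$ such that
$\min_p\max_{\cS}|p|^2=\min_p\sum_i\omega_i|p(\lambda_i)|^2$.
Both minima are over polynomials with $p(0)=1$ and $\deg p\le\tau$.
\end{imported}

\begin{proof}[Proof of Theorem~\ref{thm:sep}]
Take $c_i=\sqrt{\omega_i}$ for positive probability weights $\omega_i$. The squared GMRES residual on $(\Lambda,c)$ after $\tau<n$ steps is $\min_p\sum_i\omega_i|p(\lambda_i)|^2$. This is a least-squares problem of full column rank, so its value is continuous in the distinct nonzero nodes $\lambda_i$.

For (a), take the $n$th roots of unity, equal weights, and $\tau=n-1$. The monomials of degree below $n$ are orthonormal, so the minimum is $1$. For (b), take the nodes and weights of Imported Theorem~\ref{imp:disc}, merging equal nodes and deleting zero weights. The minimum exceeds $\eps^2$, which forces $\tau<n\le2\tau+1$.

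In each case, the required strict lower bound on the residual persists on a neighborhood of the nodes. In (b), this neighborhood contains an open set of spectra interior to $\cS$. Lemma~\ref{lem:det} gives the deterministic bounds. For almost every spectrum in these open sets, Theorem~\ref{thm:main} and Lemma~\ref{lem:generic} give $T(\cZ,0)\le150\,n^{2/3}$.
\end{proof}

\end{document}
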